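# Moser's twist theorem and the KAM theorem at the critical regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the frequency be Diophantine with exponent $\tau$. If $2\tau$ is an integer, we prove that the KAM torus survives all $C^{2\tau+1}$-small perturbations of a symplectic twist map and all $C^{2\tau+2}$-small perturbations of a Hamiltonian. This holds in every dimension, with no Hölder or Dini condition. If $2\tau$ is not an integer, the statement is false, already for twist maps of the annulus. A square-Dini condition then suffices, and the exponent two is optimal.

## 1. Introduction

Let $H_0$ be $C^\infty$ near $y_0\in\mathbb R^d$, with $D^2H_0(y_0)$ invertible. Put $\omega=\nabla H_0(y_0)$ and $F_0(x,y)=(x+\nabla H_0(y),y)$. We perturb the map $F_0$ or the Hamiltonian $H_0$ on $\mathbb T^d\times\mathcal B$, where $\mathbb T=\mathbb R/\mathbb Z$ and $\mathcal B$ is a small ball around $y_0$. We assume that for some $\gamma>0$, $\tau\ge1$ and all $k\in\mathbb Z^d\setminus\{0\}$,
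$$\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\gamma|k|^{-\tau}\ \ \text{(maps)},\qquad |k\cdot\omega|\ge\gamma|k|^{-\tau}\ \ \text{(flows)}.\tag{1.1}$$

### Previous results

* **Twist maps ($d=1$).** Moser's theorem [Mo] holds in $C^r$ for $r>2\tau+1$ (Rüssmann [R2]). For constant type ($\tau=1$), Herman proved it in $C^{3+\delta}$ [H1], and then in $C^3$ [H2], using Sobolev spaces and a result of Y. Meyer. Liu and Wang [LW] gave a new proof in $C^{3+\delta}$ for the potentials $q_n^{-4-\delta}V(q_nx)$.
* **Flows.** Persistence holds in $C^\ell$ for $\ell>2\tau+2$ (see Salamon [S]). At the exponent $2\tau+2$, the known theorems require a Dini condition. They are due to Albrecht [A] for $\tau=d-1$ and to Tong and Li [TL1] for $\tau>d-1$. Paulusch [Pa] recently obtained further regularity of the torus, again under the Dini condition.
* **Sobolev-type norms.** Pöschel [Pö] linearized vector fields on $\mathbb T^d$ assuming $\ell^1$-summability of weighted dyadic $L^2$ norms. Tong and Li [TL2, §2.1] ask about Hamiltonian analogues, and about counterexamples in scales finer than Hölder's.
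* **Destruction.** Circles can be destroyed in $C^{3-\delta}$ [H1], and in $C^{2\tau+1-\delta}$ when $\tau$ is the exact exponent [W]. Tori can be destroyed in $C^{2d-\delta}$ (Cheng and Wang [CW]).

To my knowledge, the critical exponent itself had been decided only in Herman's case.

### New results

For $r>1$ let $m=\lceil r\rceil-1$, and let $\operatorname{osc}(\delta)$ be the modulus of continuity of $D^mf$. Define
$$\|f\|_{X^r}=\|f\|_{C^m}+\begin{cases}\operatorname{Lip}(D^mf),& r\in\mathbb N,\\[1mm] \Big(\int_0^1\big(\delta^{m-r}\operatorname{osc}(\delta)\big)^2\,\frac{d\delta}{\delta}\Big)^{1/2},& r\notin\mathbb N.\end{cases}$$
For integer $r$, the space $X^r=C^{r-1,1}$ contains $C^r$.

**Theorem A.** *Assume (1.1). There is $\epsilon_0>0$ with the following property. Let $\epsilon\le\epsilon_0$, and suppose that one of the following holds:*

1. *$F$ is exact symplectic and $\|F-F_0\|_{X^{2\tau+1}}\le\epsilon$;*
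2. *$\|H-H_0\|_{X^{2\tau+2}}\le\epsilon$;*
3. *$F(x,y)=F_0(x,y+\nabla V(x))$ or $H=H_0(y)+V(x)$, where $V$ has norm at most $\epsilon$ in the Sobolev space $W^{2\tau+2,2}(\mathbb T^d)$.*

*Then $F$, respectively the flow of $H$, has an invariant Lagrangian graph $y=\nabla u(x)$, with $\|\nabla u-y_0\|_{C^\beta}\le C_\beta\epsilon$ for all $\beta<\tau+1$. The dynamics on it is conjugate to the translation, respectively the linear flow, with frequency $\omega$. The conjugacy is a homeomorphism $h$ with $h,h^{-1}\in W^{1,P}$ for all $P<\infty$.*

For $\tau=d-1$ this gives persistence under **all $C^{2d}$-small perturbations**. It removes the Dini condition from the existence statements of [A, Pa] and closes the gap with [CW]. For maps with $d=\tau=1$ it contains the existence statement of [LW]. That case is essentially Herman's, and I claim no novelty for it.

Let $F_\varphi(x,y)=(x+y,\,y+\varphi(x+y))$, where $\varphi$ is periodic with mean zero. This map is conjugate to the one in case 3, with $H_0=y^2/2$ and $V'=\varphi$. Invariant circles are always homotopically nontrivial, and $B^r_{\infty,\varkappa}$ denotes the Besov space.

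**Theorem B.** *Let $\tau\ge1$, and let the continued fraction denominators of $\alpha$ satisfy $q_{n+1}\asymp q_n^\tau$. Let $2<\varkappa\le\infty$. There are $C^\infty$ functions $\varphi$ of mean zero, arbitrarily small in $B^{2\tau+1}_{\infty,\varkappa}$, such that $F_\varphi$ has no invariant circle with rotation number $\alpha$.*

Such $\alpha$ exist for every $\tau$ (take partial quotients $a_{n+1}=\lceil q_n^{\tau-1}\rceil$), and they satisfy (1.1). For $\tau=1$ they are exactly the numbers of constant type. So Herman's $C^{3-\delta}$ counterexample improves to the Zygmund class $B^3_{\infty,\infty}$.

Since $B^r_{\infty,\infty}=C^r$ for $r\notin\mathbb N$, and $B^r_{\infty,2}\subset W^{r,2}$, the two theorems give:

**Corollary C.** *Let $\tau\ge1$. Moser's twist theorem holds in the $C^{2\tau+1}$ topology for every rotation number of Diophantine exponent $\tau$ if and only if $2\tau$ is an integer. For $\alpha$ as in Theorem B, the circle of $F_\varphi$ survives all $B^{2\tau+1}_{\infty,\varkappa}$-small $\varphi$ if and only if $\varkappa\le2$.*

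### Method

We use a Kolmogorov scheme in Lagrangian form (compare [SZ]), with one Newton step per scale. At the critical exponent the $C^1$ sizes of the corrections are only square-summable, so we have no uniform $C^1$ bound on the conjugacies. Their derivatives behave like Riesz products and stay bounded in every $L^P$ (Lemma 2). This suffices because the small divisor operator maps $L^{3/2}$ to $L^\infty$ at no extra cost (Lemma 1). Square-summability comes from smoothing the perturbation along the approximate torus (Lemma 3).

## 2. Lagrangian form and notation

Put $\ell=2\tau+2\ge4$. Set $t=1$ for maps and $t=0$ for flows. For a function $u$ with periodic derivative, write
$$\delta_vu(x)=\int_0^1Du(x+\sigma tv)\,v\,d\sigma,\qquad \partial u=\delta_\omega u,\qquad u_+=u(\cdot+t\omega).$$
So $\delta_vu$ is $u(x+v)-u(x)$ for maps and $Du(x)v$ for flows. In both cases
$$\partial_v\delta_vu(x)=Du(x+tv),\qquad \delta_v(u\circ\phi)(x)=(\delta_{\delta_v\phi(x)}u)(\phi(x)).\tag{2.1}$$

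Let $L_*$ be the local Legendre transform of $H_0$, and let $Q_0=D^2L_*(\omega)$. For flows put $v=H_y$. For maps write $F(x,y)=(x+v,y')$. In cases 1 and 2 we have $v=\nabla H_0(y)+E(x,y)$ with $\|E\|_{X^{\ell-1}}\le C\epsilon$. Hence $(x,v)$ are coordinates, and $y=\nabla L_*(v-E(x,y))$.

Define $L(x,v)$ by $L=y\cdot v-H$ for flows, so that $dL=y\,dv-H_x\,dx$. For maps define it by $dL=y'dv+(y'-y)\,dx$, which is an exact form. The implicit function theorem and the chain rule give
$$L=L_*(v)+f(x,v),\qquad \|f\|_{X^\ell}\le C\epsilon$$
near $v=\omega$. After a cutoff in $v$, we may assume this bound on $\mathbb T^d\times\mathbb R^d$. In case 3, $f=\pm V(x)$.

Put $\Lambda(x,v)=L(x,v)-\delta_vu(x)$. It suffices to find $u\in C^2$, a map $Y\in C^1$ close to $\omega$, and a homeomorphism $h$, with the stated regularity, such that
$$\Lambda(x,Y(x))=\text{const},\qquad \Lambda_v(x,Y(x))=0,\qquad \partial h=Y\circ h.\tag{2.2}$$
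Indeed, for flows (2.2) says that $H(x,\nabla u)$ is constant and $Y=H_y(x,\nabla u)$. For maps, differentiating the first identity gives $\Lambda_x(x,Y)=0$, and hence $F(x,\nabla u(x))=(x+Y,\nabla u(x+Y))$.

Fix an integer $s>\ell$. Let $N_j=K^j$, where $K\ge2$ will be large. **Constants $C_0$ do not depend on $K$, while constants $C$ may.** Neither depends on $j$ or $\epsilon$. Write $\langle F\rangle$ for the mean of $F$, and set
$$|F|_N=\sum_{k\le s}N^{-k}|D^kF|,\qquad \|F\|_{P,N}=\big\|\,|F|_N\big\|_{L^P(\mathbb T^d)}.$$
The Leibniz and chain rules give the pointwise bounds
$$|FG|_N\le C_0|F|_N|G|_N,\qquad |F\circ g|_N\le C_0(1+|Dg|_N)^s\,|F|_N\circ g.\tag{2.3}$$

## 3. Three lemmas

The first lemma is a variant of Rüssmann's estimate [R1].

**Lemma 1.** *If $F$ is a trigonometric polynomial of degree at most $R$ and mean zero, then $\|\partial^{-1}F\|_\infty\le C_0R^\tau\|F\|_{L^{3/2}}$.*

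*Proof.* The points $k\cdot\omega$, $|k|\le R$, are $\gamma(2R)^{-\tau}$-separated in $\mathbb T$, respectively $\mathbb R$. So the reciprocals of the eigenvalues of $\partial$ with $0<|k|\le R$ have $\ell^{3/2}$ norm at most $C_0R^\tau$. Apply Hölder's inequality and the Hausdorff–Young inequality $\|\hat F\|_{\ell^3}\le\|F\|_{L^{3/2}}$. ∎

**Lemma 2.** *The following holds for all small $\zeta>0$, uniformly in $K$. Let $h_0=\mathrm{id}$ and $h_{i+1}=h_i\circ(\mathrm{id}+w_i)$, where $w_i$ is periodic and*
$$\|D^kw_i\|_\infty\le\zeta_iN_i^{k-1}\quad(0\le k\le s+3),\qquad \sum_{i<j}\zeta_i^2\le\zeta^2 .$$
*Put $h=h_j$, $N=N_j$ and $\mathsf W=|Dh|_N+|(Dh)^{-1}|_N$. Then:*

(a) *$|(Dh)^{-1}D^kh|\le C_0N^{k-1}$ for $1\le k\le s+3$;*

(b) *$\|\mathsf W\|_\infty\le C_0e^{2\sqrt j}$;*

(c) *$\|\mathsf W\|_{L^P}\le C_0(P)$ for all $P<\infty$, and $\|(Dh)^{-1}-I\|_{L^2}\le C_0\zeta$.*

*Proof.* Let $\Gamma_i=\sum_{k=2}^{s+3}N_i^{1-k}\|(Dh_i)^{-1}D^kh_i\|_\infty$. In the chain rule for $D^kh_{i+1}$, every term except the one containing $D^kh_i$ has a factor $D^lw_i$ with $l\ge2$. Since $K^{1-k}\le\frac12$,
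$$\Gamma_{i+1}\le\tfrac12\big[(1+C_0\zeta_i)\Gamma_i+C_0\zeta_i\big]\le\tfrac34\Gamma_i+C_0\zeta_i .$$
As $\Gamma_0=0$, we get $\sum_{i\le j}\Gamma_i^2\le C_0\zeta^2$. This proves (a), and (a) implies $\mathsf W\le C_0(|Dh|+|(Dh)^{-1}|)$. Then (b) follows from $\sum_{i<j}\zeta_i\le\sqrt j$.

For (c), let $P\ge2$ and $\Omega(A)=|A|^P+|A^{-1}|^P$, with Hilbert–Schmidt norms. Let $\Phi(A)$ be either $\Omega(A)$ or $|A^{-1}-I|^2$. Write $(\mathrm{id}+w_i)^{-1}=\mathrm{id}+\bar w$, so that $|\bar w|\le\zeta_i/N_i$ and $|D\bar w|\le2\zeta_i$. A change of variables gives
$$\int\Phi(Dh_{i+1})=\int\Phi\big(Dh_i\,(I+D\bar w)^{-1}\big)\det(I+D\bar w).$$
The map $E\mapsto\Phi(A(I+E))$ has $C^2$ norm at most $C_0\Omega(A)$ near $E=0$. So the last integrand equals
$$\Phi(Dh_i)+\Phi_1(Dh_i)[D\bar w]+O\big(\zeta_i^2\,\Omega(Dh_i)\big),$$
where $\Phi_1(A)[E]=\Phi(A)\operatorname{tr}E-D\Phi(A)[AE]$. For the same reason, the gradient of $\Phi_1(Dh_i)$ is at most $C_0N_i\Gamma_i\,\Omega(Dh_i)$. Integrating the linear term by parts gives
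$$\Big|\int\Phi(Dh_{i+1})-\int\Phi(Dh_i)\Big|\le C_0(P)\,\zeta_i(\zeta_i+\Gamma_i)\int\Omega(Dh_i).$$
Finally $\sum\zeta_i(\zeta_i+\Gamma_i)\le C_0\zeta^2$. The two choices of $\Phi$ give the two claims in turn. ∎

Next we smooth $f$ along a sequence of graphs $v=Y_j(x)$, with $Y_0=\omega$ and
$$\|D^k(Y_{i+1}-Y_i)\|_\infty\le\zeta N_i^{k-3/2}\qquad(0\le k\le s+2),\tag{3.1}$$
where $\zeta\le1$.

**Lemma 3.** *Let $Y_0,\dots,Y_J$ be smooth and satisfy (3.1). There are smooth functions $f_j(x,v)$, depending only on $f$, $N_j$ and $Y_j$, with the following properties. Put $\Delta_j=f_{j+1}-f_j$.*

(a) *For $|v-Y_j(x)|\le1/N_j$ and $k\le s+1$,*
$$|f_j-f|+|\partial_v(f_j-f)|\le \frac{C\epsilon}{N_j},\qquad |D^k\partial_v^2f_j|\le C\epsilon N_j^k,\qquad |D^k\partial_v\Delta_j|\le C\epsilon N_j^{k+1-\ell}.$$
*For $j=0$ we also have $|D^kf_0|\le C\epsilon$ there.*

(b) *The numbers $\epsilon_j=N_j^\ell\,\|\Delta_j(\cdot,Y_{j+1})\|_{2,N_j}$ satisfy $\sum_{j<J}\epsilon_j^2\le C\epsilon^2$.*

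*Proof.* In case 3 let $f_j$ be the Fourier truncation of $f$ at order $N_j$. Then (b) is Plancherel's theorem. Part (a) holds because all $v$-derivatives vanish and $\ell\ge\max(4,2d)$, by Dirichlet's theorem.

In cases 1 and 2 let $m=\lceil\ell\rceil-1$, and let $T_zf$ be the Taylor polynomial of degree $m$ at $z$. Take a smooth $\vartheta$ supported in the unit ball, with integral one and vanishing moments of orders $1,\dots,m+1$. Define the averaged Taylor polynomial
$$f_j(x,v)=\int N_j^d\,\vartheta(N_j(x-x'))\,\big(T_{(x',Y_j(x'))}f\big)(x,v)\,dx'.\tag{3.2}$$
This operation reproduces polynomials of degree at most $m$, and the $Y_j$ are uniformly Lipschitz. Let $z=(x,v)$ with $|v-Y_j(x)|\le2K/N_j$. Applying (3.2) to $f-T_zf$ gives
$$|D^k(f_j-T_zf)(z)|\le CN_j^{k-m}\operatorname{osc}(1/N_j)\le C\epsilon N_j^{k-\ell}\qquad(k\le s+3).$$
This proves (a). It also gives $\epsilon_j\le CN_j^{\ell-m}\operatorname{osc}(1/N_j)$, which proves (b) when $\ell\notin\mathbb N$.

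Now let $\ell=m+1$. Fix $j<J$ and $x_0$. Put $N=N_j$ and $\mathcal D=B(x_0,1/N)$, and let $Z$ be the affine map tangent to $Y_j$ at $x_0$. By (3.1),
$$|Y_i-Z|\le CN^{-3/2}\ \text{ on }\mathcal D\quad(j\le i\le J),\qquad |D^k(Y_{j+1}-Z)(x_0)|\le CN^{k-3/2}\quad(k\le s).$$

*Flattening the graphs.* Write out $D^k[\Delta_j(\cdot,Y_{j+1})](x_0)$ using (3.2). We claim that replacing $Y_j$ and $Y_{j+1}$ everywhere by $Z$ changes it by at most $C\epsilon N^{k-\ell-1/2}$. To see this, subtract $T_{(x_0,Z(x_0))}f$ from $f$, dilate by $N$, and divide by $\epsilon N^{-\ell}$. The new function is bounded in $C^{m,1}$ on fixed balls, so its Taylor coefficients are Lipschitz in the base point. No derivative falls on these coefficients. The base points and the $s$-jet of the evaluation graph move by $O(N^{-1/2})$. This proves the claim.

*The flat expression.* After the replacement we have a linear functional $\mathcal R_k$ of $F(x)=f(x,Z(x))$. By the moment conditions it annihilates polynomials of degree at most $m+1$. Also
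$$|\mathcal R_kF|\le C\sum_{i\le m}N^{k-i}\operatorname{avg}_{\mathcal D}|D^iF|.$$
Let $P$ be the polynomial of degree at most $m+1$ such that all derivatives of $F-P$ of order at most $m+1$ have zero integral against a standard bump on $\mathcal D$. The map $D^mF\mapsto D^mP$ is the restriction of an $L^1(\mathcal D)$-bounded projection onto affine maps. By Poincaré's inequality,
$$|\mathcal R_kF|\le CN^{k-m}\operatorname{avg}_{\mathcal D}|D^m(F-P)|\le CN^{k-m}\inf_{A\text{ affine}}\operatorname{avg}_{\mathcal D}|D^mF-A|.$$

*Summation.* The periodic function $g(x)=(D^mf)(x,Y_J(x))$ is $C\epsilon$-Lipschitz and does not depend on $j$. On $\mathcal D$, the tensor $D^mF$ is a constant bounded linear image of $g$, up to an error $C\epsilon N^{-3/2}$. Let $g^N$ be the Fourier truncation of $g$ at order $N$. Then
$$N^\ell|\Delta_j(\cdot,Y_{j+1})|_N(x_0)\le C\epsilon N^{-1/2}+CN\operatorname*{avg}_{|\xi|\le1/N}\big|g(x_0+\xi)-g(x_0)-Dg^N(x_0)\xi\big|.$$
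We conclude as in the $L^2$ case of Dorronsoro's theorem [D]. By Plancherel,
$$\epsilon_j^2\le C\epsilon^2N_j^{-1}+C\sum_k|\hat g_k|^2\min\big(|k|^4N_j^{-2},\,N_j^2\big).$$
The sum over $j$ is at most $C\epsilon^2+C\|Dg\|_{L^2}^2\le C\epsilon^2$. ∎

## 4. Proof of Theorem A

### 4.1. The induction

At stage $j$ we have a smooth diffeomorphism $h=h_j$ and a smooth function $u=u_j$ with periodic gradient. We start from $h_0=\mathrm{id}$ and $u_0=y_0\cdot x$. Put
$$N=N_j,\qquad\rho=N^{-\tau-1}\le N^{-2},\qquad Y=Y_j=(\partial h)\circ h^{-1},\qquad\Lambda=L_*+f_j-\delta_vu .$$
Let $a,B,Q$ be the values of $\Lambda,\Lambda_v,\Lambda_{vv}$ at $(h(\theta),\partial h(\theta))$. Set
$$M=(Dh)_+,\qquad b=M^{-1}Q^{-1}B,\qquad G=M^{-1}Q^{-1}M^{-T}.$$
With $p=8d$, the normalized errors are
$$\mathsf a=\rho^{-2}\inf_{c\in\mathbb R}\|a-c\|_{3/2,N},\qquad \mathsf b=\rho^{-1}\|b\|_{p,N},\qquad e=e_j=\mathsf a+\mathsf b .$$

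We will choose $\zeta$, $K$, $C_1$ and $\epsilon_0$, in this order. The inductive hypotheses are:

* **(I1)** $h_0,\dots,h_j$ satisfy the hypotheses of Lemma 2.
* **(I2)** For $i<j$, (3.1) holds, and the same bounds hold for $\nabla u_{i+1}-\nabla u_i$.
* **(I3)** $\sum_{i\le j}e_i^2\le C_1^2\epsilon^2$.

They hold for $j=0$, since $e_0\le C\epsilon$ by Lemma 3(a).

Suppose that $|Z-Y|\le1/N$ and $\|Z-\omega\|_\infty+\|DZ\|_{\infty,N}\le C_0\zeta$. Since $\Lambda_{vv}=D^2L_*+\partial_v^2f_j-tD^2u(x+tv)$, (I2) and Lemma 3(a) give
$$\|\Lambda_{vv}(\cdot,Z)-Q_0\|_{\infty,N}\le C_0\zeta+C\epsilon,\qquad\|\Lambda_{vvv}(\cdot,Z)\|_{\infty,N}\le CN.\tag{4.1}$$
This applies to $Z=Y$. For small $\zeta$ and $\epsilon$, the matrix $Q$ is therefore uniformly close to $Q_0$, and $|Q^{\pm1}|_N\le C_0\mathsf W^s$ by (2.3). By Lemma 2(c), $\langle G\rangle$ is within $C_0\zeta+C\epsilon$ of $Q_0^{-1}$. Fix $\zeta$ small enough. Then Lemma 2(c) and Hölder's inequality give
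$$\|G\|_{p,N}\le C_0,\qquad|\langle G\rangle^{-1}|\le C_0,\qquad\|B\|_{4,N}\le Ce\rho.\tag{4.2}$$

Terms with a power of $N$ to spare will be estimated in the sup norm. Write $F=\mathcal O(\lambda)$ if $\|F\|_{\infty,N}\le C_\mu\lambda N^\mu$ for every $\mu>0$. By Lemma 2(a,b), we have $(Dh)^{\pm1},Q^{\pm1}=\mathcal O(1)$ and $D^2h=\mathcal O(N)$. Such bounds are preserved by composition with $h^{\pm1}$.

### 4.2. The step

Let $\Pi$ be a standard smooth Fourier cutoff, equal to $1$ for $|k|\le KN$ and to $0$ for $|k|\ge2KN$. It is uniformly bounded on every $L^P$, and Jackson's inequality gives
$$\|(1-\Pi)F\|_{P,KN}\le C_0K^{-s}\|F\|_{P,N}.\tag{4.3}$$
Define
$$S=c\cdot\theta+\partial^{-1}\Pi(a-\langle a\rangle),\qquad R=G\,\nabla S_+-b,\qquad\eta=\Pi R,\qquad w=\partial^{-1}\eta,$$
where $c\in\mathbb R^d$ is determined by $\langle R\rangle=0$. Tildes will denote stage $j+1$. Put
$$\phi=\mathrm{id}+w,\qquad\tilde h=h\circ\phi,\qquad U=S\circ h^{-1},\qquad\tilde u=u+U.$$

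Lemma 1, (4.2) and Bernstein's inequalities give $|c|\le(C_0\mathsf b+C\mathsf a)\rho$, and then
$$\begin{gathered}\|\nabla S\|_\infty\le Ce\rho,\qquad\|R\|_{p,N}+\|\eta\|_{p,N}\le(C_0\mathsf b+C\mathsf a)\rho,\\ \|\eta\|_\infty\le Ce\rho N^{1/8},\qquad\|w\|_\infty\le Ce/N.\end{gathered}\tag{4.4}$$
Each further derivative of the trigonometric polynomials $\nabla S,\eta,w$ costs a factor $CN$. So we may take $\zeta_j=Ce_j$. For small $\epsilon$, (I3) then gives (I1) at stage $j+1$.

Write $\phi^{-1}=\mathrm{id}+\bar w$ and $\bar\eta=\eta\circ\phi^{-1}$. For $0\le\sigma\le1$ put $\Theta_\sigma=\mathrm{id}+t\omega+\sigma t\bar\eta$. The differentials of $\phi$, $\mathrm{id}+\sigma\bar w$ and $\Theta_\sigma$ are within $Ce$ of $I$ in the norm $\|\cdot\|_{\infty,N}$. Composition with these maps therefore changes our norms by at most a factor $C_0$. In particular, from $\bar\eta-\eta=\int_0^1D\eta\circ(\mathrm{id}+\sigma\bar w)\,\bar w\,d\sigma$ we get
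$$\|\bar\eta-\eta\|_{p,N}\le Ce^2\rho.\tag{4.5}$$

Since $\partial\phi=\omega+\eta$, (2.1) gives
$$\tilde Y\circ h=\delta_{\omega+\bar\eta}h=\partial h+\xi,\qquad\xi=\int_0^1(Dh\circ\Theta_\sigma)\,\bar\eta\,d\sigma .$$
By (4.4), Lemma 2 and $\rho\le N^{-2}$,
$$\|\xi\|_{4,N}\le Ce\rho,\qquad\xi=\mathcal O(e\rho N^{1/8}),\qquad\xi=M\bar\eta+\mathcal O(e^2\rho N^{-3/4}).\tag{4.6}$$
Now $\tilde Y-Y=\xi\circ h^{-1}$ and $\nabla U=(Dh^{-T}\nabla S)\circ h^{-1}$. By Lemma 2(a,b), for $k\le s+2$ and every $\mu>0$,
$$\|D^k(\tilde Y-Y)\|_\infty\le C_\mu e\rho N^{k+1/8+\mu},\qquad\|D^k\nabla U\|_\infty\le C_\mu e\rho N^{k+\mu}.\tag{4.7}$$
For small $\epsilon$ this gives (I2) at stage $j+1$. It also shows that (4.1) applies to $Z=Y+\sigma(\tilde Y-Y)$.

### 4.3. The new errors

We have $\tilde\Lambda=\Lambda-\delta_vU+\Delta_j$. The functions $\tilde a,\tilde B,\tilde Q$, composed with $\phi^{-1}$, are the values of $\tilde\Lambda,\tilde\Lambda_v,\tilde\Lambda_{vv}$ at $(h,\partial h+\xi)$. At this point $\delta_vU=\delta_{\omega+\bar\eta}S$ and $x+tv=h\circ\Theta_1$.

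**The error $\tilde{\mathsf a}$.** Taylor's formula gives
$$\begin{aligned}\tilde a\circ\phi^{-1}={}&(a-\partial S)+B\cdot\xi+\int_0^1(1-\sigma)\Lambda_{vv}(h,\partial h+\sigma\xi)[\xi,\xi]\,d\sigma\\&-\int_0^1(\nabla S\circ\Theta_\sigma)\cdot\bar\eta\,d\sigma+\Delta_j(\cdot,\tilde Y)\circ h .\end{aligned}$$
The first term is $(1-\Pi)a$ plus a constant, so (4.3) applies to it.

The next three terms have $\|\cdot\|_{3/2,N}$ norm at most $Ce^2\rho^2$. This follows from (4.2), (4.4), (4.6) and Hölder's inequality, since $|\Lambda_{vv}(h,\partial h+\sigma\xi)|_N\le C\mathsf W^s$ is bounded in $L^6$.

For the last term we use
$$\|F\circ h\|_{3/2,N}\le C\|\mathsf W^s(\det Dh)^{-1/2}\|_{L^6}\|F\|_{2,N}\le C\|F\|_{2,N}.$$
Altogether,
$$\tilde{\mathsf a}\le C_0K^{\ell-s}\mathsf a+Ce^2+C\epsilon_j.\tag{4.8}$$

**The error $\tilde{\mathsf b}$.** By (2.1),
$$\tilde B\circ\phi^{-1}=\Lambda_v(h,\partial h+\xi)-(Dh^{-T}\nabla S)\circ\Theta_1+\partial_v\Delta_j(h,\partial h+\xi).$$
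By (4.1), (4.4), (4.6) and Lemma 3(a), the three terms are, respectively,
$$B+QM\bar\eta+\mathcal O(e^2\rho N^{-3/4}),\qquad -M^{-T}\nabla S_++\mathcal O(e^2\rho N^{-3/4}),\qquad\mathcal O(\epsilon\rho N^{-1}).$$
Hence
$$\tilde B\circ\phi^{-1}=QM(\bar\eta-R)+\mathcal O\big((e^2+\epsilon)\rho N^{-3/4}\big).$$
The same estimates and (4.7) give
$$\tilde Q\circ\phi^{-1}=Q+\mathcal O\big((e+\epsilon)N^{-3/4}\big),\qquad Dh\circ\Theta_1=M+\mathcal O(eN^{-3/4}).$$
Since $\phi_+=\Theta_1\circ\phi$, we have $\tilde M=(Dh\circ\Theta_1\circ\phi)\,(D\phi)_+$. Therefore
$$\tilde b=(D\phi)_+^{-1}\,\big[(I+E_1)(\bar\eta-R)+E_2\big]\circ\phi,$$
where $E_1=\mathcal O((e+\epsilon)N^{-3/4})$ and $E_2=\mathcal O((e^2+\epsilon)\rho N^{-3/4})$. The factor $QM$ has cancelled from the main term, so no integrability is lost.

Finally $\bar\eta-R=(\bar\eta-\eta)-(1-\Pi)R$. So (4.3)–(4.5) give
$$\tilde{\mathsf b}\le C_0K^{\tau+1-s}\mathsf b+C_2\mathsf a+Ce^2+C\epsilon N^{-1/2},\tag{4.9}$$
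with a constant $C_2\ge1$ that depends on $K$.

### 4.4. Conclusion

Fix $K$ so that $C_0K^{\ell-s}\le\frac14$, and put $\mathsf x_j=\mathsf a_j+\mathsf b_j/(4C_2)$. By (4.8), (4.9) and (I3), for small $\epsilon$,
$$\mathsf x_{j+1}\le\tfrac12\mathsf x_j+C\mathsf x_j^2+C(\epsilon_j+\epsilon N_j^{-1/2})\le\tfrac34\mathsf x_j+C(\epsilon_j+\epsilon N_j^{-1/2}).$$
The same inequality holds at all earlier stages. Lemma 3(b) with $J=j+1$ now gives $\sum_{i\le j+1}e_i^2\le C\epsilon^2$, with $C$ independent of $C_1$. Choosing $C_1^2\ge C$ closes the induction.

By (4.7), $Y_j\to Y$ in $C^1$, and $\nabla u_j\to\nabla u$ in $C^\beta$ for all $\beta<\tau+1$, with the stated bound. The increments of $h_j$ and $h_j^{-1}$ are at most $Ce^{2\sqrt j}/N_j$. So $h_j$ converges uniformly to a homeomorphism $h$, and $h^{\pm1}\in W^{1,P}$ by Lemma 2(c).

By Lemma 3(a), $a_j$ and $B_j$ converge uniformly to the corresponding quantities for $L,u,h$. Since $\inf_c\|a_j-c\|_{L^{3/2}}\to0$ and $\|B_j\|_{L^4}\to0$, the first two identities of (2.2) hold. The third follows from $\partial h_j=Y_j\circ h_j$, taken in integrated form for flows. ∎

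## 5. Proof of Theorem B

The notation of this section is independent of §§2–4. We first distort the conjugacy over many scales, which makes later perturbations cheaper (Lemma 4). We then add a pendulum potential (Lemma 5) and a bump (Lemma 6). The last two steps follow the pattern of [H1, Ma].

Let $r=2\tau+1$ and $k_0=\lfloor r\rfloor+1$. Throughout, $p/q$ is a convergent of $\alpha$ with $q$ large, $p'/q'$ is the next one, and $\nu=q\alpha-p$. Thus $|\nu|\asymp q^{-\tau}$ and $|\nu|<1/q'$.

Say that $\varphi$ has *size $c$ at scale $q$* if $\|D^k\varphi\|_\infty\le cq^{k-r}$ for $0\le k\le k_0$. Its $j$-th Littlewood–Paley block, multiplied by $2^{jr}$, is then at most $Cc\min\{(2^j/q)^r,(q/2^j)^{k_0-r}\}$. So if $\varphi_i$ has size $c_i$ at scale $Q_i$, and $Q_{i+1}\ge2Q_i$, then
$$\Big\|\sum\varphi_i\Big\|_{B^r_{\infty,\varkappa}}\le C\|(c_i)\|_{\ell^\varkappa}.\tag{5.1}$$

We use Birkhoff's graph theorem and Herman's formula [H1]. The invariant circles of $F_\varphi$ are exactly the graphs of $g-\mathrm{id}$, where $g$ lifts an increasing circle homeomorphism and
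$$g+g^{-1}-2\,\mathrm{id}=\varphi.$$
If $\|\varphi'\|_\infty\le1$, it follows that $g$ and $g^{-1}$ are $3$-Lipschitz.

For a lift $h$ of a smooth increasing circle diffeomorphism, put
$$g_h=h(h^{-1}+\alpha),\qquad\varphi_h=g_h+g_h^{-1}-2\,\mathrm{id},\qquad M(h)=\int_0^1(h')^{-2}\ge1.$$
The function $\varphi_h$ has mean zero. Fix a large integer $n_*$ and then a small $\sigma>0$, both depending only on $\tau$. Call $h$ *$q$-slow* if
$$\|\varphi_h'\|_\infty\le1,\qquad\|h'\|_{C^{n_*}}+\|1/h'\|_\infty\le q^\sigma .$$
In expressions $q^{C\sigma}$, the constant $C$ depends only on $\tau$ and $n_*$.

For such $h$, write $h_\pm=h(\cdot\pm\alpha)$ and define
$$\mathfrak m=\int_0^1\frac1{h'h'_+},\qquad\beta=\frac1{\mathfrak m\,h'h'_+},\qquad\chi=\frac{h'\kappa(h')}{\int_0^1h'\kappa(h')}.$$
Here $\kappa$ is a fixed smooth function with values in $[0,1]$, equal to $0$ on $(0,\frac14]$ and to $1$ on $[\frac12,\infty)$. Then $\langle\beta\rangle=\langle\chi\rangle=1$ and $M(h)/3\le\mathfrak m\le q^{2\sigma}$. The denominator of $\chi$ is at least $\frac12$, and $h'\ge\frac14$ on the support of $\chi$. Hence, for smooth periodic $A$ and $k\le k_0$,
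$$\Big\|D^k\Big[\Big(\frac{\chi}{h'}A(q\,\cdot)\Big)\circ h^{-1}\Big]\Big\|_\infty\le C\|A\|_{C^{k_0}}q^k.\tag{5.2}$$

### 5.1. Increasing the distortion

**Lemma 4.** *Let $\varrho>0$ be smooth, periodic and nonconstant, with mean one. Put $P=1/\varrho-1$. If $q\ge q(\varrho)$ and $h$ is $q$-slow, there is a smooth diffeomorphism $\tilde h$ such that:*

(a) *$\varphi_{\tilde h}-\varphi_h$ has size $C\|P'(1+P)\|_{C^{k_0}}/M(h)$ at scale $q$;*

(b) *$M(\tilde h)=(1+o(1))\,M(h)\int_0^1\varrho^3$ as $q\to\infty$, uniformly in $h$;*

(c) *$\|\tilde h'\|_{C^{n_*}}+\|1/\tilde h'\|_\infty\le q^{A_0}$.*

*The constants $C$ and $A_0$ do not depend on $\varrho$.*

*Proof.* We use functions of $(\theta,y)\in\mathbb T^2$, evaluated at $y=q\theta$. The functions $\beta,\chi$ depend on $\theta$, and $P,\varrho$ depend on $y$. Write $\partial W=W(\theta+\alpha,y)-W(\theta,y)$. Let $W_0(y)$ satisfy $W_0'=\varrho-1$, and solve successively
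$$\begin{aligned}P_1(\theta,y)-P_1(\theta-\alpha,y)&=\chi P'(1+P)-P'\big(1+\beta(\theta-\alpha)P\big),\\-\partial W_1&=\varrho(1+\beta P)-1,\\-\partial W_2&=\varrho\beta(P_1+P_2)+\tfrac12(1+\beta P)^2\varrho'+(1+\beta P)\,\partial_yW_1(\theta+\alpha,y).\end{aligned}$$
The first two right sides have zero $\theta$-mean. We choose $P_2(y)$ so that the third does too. Since $\alpha$ is Diophantine and $n_*$ is large, all these functions have $C^{k_0+5}$ norm at most $C_\varrho q^{C\sigma}$.

In this proof, $\mathcal O(\lambda)$ denotes a function of $\theta$ whose $k$-th derivative is at most $C_\varrho|\lambda|q^{k+C\sigma}$ for $k\le k_0$. Set
$$v=\frac\nu q\,\beta\,(P+\nu P_1+\nu P_2),\qquad G=\theta+\alpha+v,\qquad\psi=\theta+\frac1q(W_0+\nu W_1+\nu^2W_2).$$
Then $\psi'=\varrho(q\theta)+\mathcal O(1/q)$, so $\psi$ is a diffeomorphism. Put $\tilde h=h\circ\psi^{-1}$.

The map $G$ moves $y$ by $\nu+qv$ modulo $1$. In the Taylor expansion of $q(\psi\circ G-\psi-\alpha)$, the terms of order $\nu$ and $\nu^2$ vanish by the equations for $W_1$ and $W_2$. The remainder is $\mathcal O(\nu^2/q)$. Therefore
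$$\psi^{-1}(\psi\pm\alpha)=G^{\pm1}+\mathcal O(\nu^2/q^2).$$
With $v_-=v(\cdot-\alpha)$, we also have $G^{-1}=\theta-\alpha-v_-+v_-v_-'+\mathcal O(\nu^2/q^2)$. Consequently
$$h'\cdot(\varphi_{\tilde h}-\varphi_h)\circ h=h'h_+'v-h'h_-'v_-(1-v_-')+\mathcal O(\nu^2/q^2).$$

Here $h'h'_+v=\frac{\nu}{q\mathfrak m}(P+\nu P_1+\nu P_2)$, and $h'h'_-v_-$ is the same expression evaluated at $(\theta-\alpha,y-\nu)$. Moreover $v_-'=\nu\beta(\theta-\alpha)P'+\mathcal O(\nu/q)$. By the equation for $P_1$,
$$h'\cdot(\varphi_{\tilde h}-\varphi_h)\circ h=\frac{\nu^2}{q\mathfrak m}\,\chi P'(1+P)+\mathcal O(\nu^2/q^2).$$
Now (a) follows from (5.2), since $\nu^2/q\asymp q^{-r}$ and $M(h)/3\le\mathfrak m\le q^{2\sigma}$.

For (b), a change of variables and an integration by parts give
$$M(\tilde h)=\int(\psi')^3(h')^{-2}=M(h)\int\varrho^3+O(q^{-1+C\sigma}).$$

Finally, $\|\tilde h'\|_{C^{k_0+1}}$ and $\|1/\tilde h'\|_\infty$ are bounded by a fixed power of $q$. Mollify $\tilde h$ at scale $q^{-A}$, with $A$ a large constant. This changes $\varphi_{\tilde h}$ in $C^{k_0}$, and $M(\tilde h)$, by less than $q^{-r-1}$. So (a) and (b) persist, and (c) holds. ∎

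### 5.2. Concentrating the invariant measure

From now on $T=(\log q)^2$.

**Lemma 5.** *Let $q$ be large and $h$ be $q$-slow. There is a smooth $\varphi_1$ of mean zero, of size $CT^2/M(h)$ at scale $q$, with the following property. If $F_{\varphi_h+\varphi_1}$ has an invariant circle with rotation number $\alpha$, then its invariant probability $\mu$ gives mass at least $1/(2q)$ to some closed $x$-interval of length at most $e^{-T/5}$.*

*Proof.* Let $\lambda=T|\nu|$, and define
$$f=-\frac{\lambda^2}{2\pi q^2\mathfrak m}\,(\chi\cos2\pi q\theta)',\qquad\varphi_1\circ h=f/h' .$$
Then $\varphi_1$ has mean zero. Its size follows from (5.2), since the term containing $\chi'$ is smaller by a factor $q^{-1+C\sigma}$. Suppose that the circle $\Gamma$ exists.

*Coordinates.* For an orbit with projection $(x_i)$, put $x_i=h(\theta_i)$ and $I_i=h'(\theta_i)(x_{i+1}-g_h(x_i))$. Then
$$h(\theta_{i+1})=h(\theta_i+\alpha)+\frac{I_i}{h'(\theta_i)},\qquad I_{i+1}=h'(\theta_{i+1})\big(h(\theta_{i+1}-\alpha)-h(\theta_i)\big)+f(\theta_{i+1}).$$
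Up to terms quadratic in $I_i$, these read $\theta_{i+1}=\theta_i+\alpha+\mathfrak m\beta(\theta_i)I_i$ and $I_{i+1}=I_i+f(\theta_{i+1})$.

Rescale by $y_i=q\theta_i-ip$ and $z_i=q\mathfrak mI_i/\lambda$, and let $Z=q^{4\sigma}$. For $|z_i|\le3Z$,
$$\begin{aligned}y_{i+1}&=y_i+\nu+\lambda\beta(\theta_i)z_i+O(\lambda q^{-1+C\sigma}),\\ z_{i+1}&=z_i+\lambda\chi(\theta_i+\alpha)\sin2\pi y_i+O(\lambda q^{-1+C\sigma}).\end{aligned}\tag{5.3}$$
The error bounds hold in $C^1$ with respect to $(y_i,z_i)$.

*Step 1: $|z|<Z$ on $\Gamma$.* The circle meets $z=0$. Otherwise $\theta_1-\theta_0-\alpha$ would have constant sign, and the rotation number would not be $\alpha$. By connectedness, it suffices to exclude $|z_0|=Z$.

Suppose $|z_0|=Z$. For $i\le q'$, (5.3) gives $|z_i-z_0|\le3Tq^\sigma\le Z/2$. Since $\beta\ge q^{-4\sigma}$, each $\theta_{i+1}-\theta_i-\alpha$ then has the sign of $z_0$ and modulus greater than $|\nu|/q$. So $\theta_q-\theta_0-p$ and $\theta_{q'}-\theta_0-p'$ have the same sign. This is impossible, because $\alpha$ lies between $p/q$ and $p'/q'$.

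*Step 2: averaging.* Let $n=\lfloor\sqrt q\rfloor$ and $\varsigma=n\lambda\le Tq^{-1/2}$. The functions $\beta-1$ and $\chi-1$ are coboundaries, so their Birkhoff sums over the rotation are $O(q^{C\sigma})$ in $C^1$. Also $n|\nu|=\varsigma/T$. Composing $n$ steps of (5.3), we find that $w_j=(y_{jn},z_{jn})$ satisfies $w_{j+1}=\Phi_j(w_j)$, where
$$\Phi_j(y,z)=(y,z)+\varsigma\,\big[(z,\sin2\pi y)+o(1)\big].\tag{5.4}$$
Here $o(1)\to0$ in $C^1(\{|z|\le2Z\})$ as $q\to\infty$, uniformly in $j$ and $h$. So (5.4) is an Euler scheme with time step $\varsigma$ for the pendulum with energy $E=\frac12z^2+\frac1{2\pi}\cos2\pi y$.

*Step 3: $E\ge\frac1{2\pi}-o(1)$ on $\Gamma$.* Otherwise, along a sequence $q\to\infty$, orbits on $\Gamma$ converge (modulo integer translations of $y$) to a librating solution $y(t)$ or to the centre. Compare each with a second orbit on $\Gamma$ starting just to its right. The dynamics on $\Gamma$ preserves order. So a subsequence of the normalized differences converges to a nonzero solution $\xi\ge0$ of
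$$\ddot\xi=2\pi\cos(2\pi y(t))\,\xi .$$
This equation has a nonzero solution with infinitely many zeros: $\dot y$ for a libration, and a sine at the centre. By Sturm's separation theorem $\xi$ changes sign, a contradiction.

*Step 4: many orbits stay in one cell.* By Step 3, $|z|\ge\frac12$ on each arc $\mathcal A_l=\{q\theta\in[l+\frac14,l+\frac34]\}$ of $\Gamma$, where $l\in\mathbb Z/q\mathbb Z$. One iterate sends the midpoint of $\mathcal A_l$ into $\mathcal A_{l+p}$ and changes $z$ by $o(1)$. Since $p$ and $q$ are coprime, $z$ has the same sign on all these arcs. By (5.4), the integer $l_j=\lfloor y_{jn}+\frac12\rfloor$ is monotone in $j$, in the same direction for all orbits.

Let $k=\lfloor1/(4n|\nu|)\rfloor$, so that $k\varsigma=T/4+o(1)$. By invariance of $\mu$, the mean of $l_k-l_{-k}$ equals the mean of $y_{kn}-y_{-kn}$. This is $2kn\nu$, of modulus at most $\frac12$. So $l_j$ is constant for $|j|\le k$ on a set of measure at least $\frac12$. Hence there is a set $\mathcal S$ with $\mu(\mathcal S)\ge1/(2q)$ on which this constant, for suitable lifts, is one fixed integer $l$.

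*Step 5: $\mathcal S$ is exponentially short.* The only complete pendulum orbit with $E\ge\frac1{2\pi}$ and $|y-l|\le\frac12$ is the saddle $(l,0)$. Also, by (5.4), an orbit that stays in this strip for unit time has bounded $z$. By compactness, for each $\delta>0$ there is $t_0$ such that, for large $q$, all orbits from $\mathcal S$ are $\delta$-close to the saddle for $|j|\varsigma\le T/4-t_0$.

Fix $\delta$ small. Write the difference of two such orbits as $(\xi^+_j,\xi^-_j)$ in the eigenbasis of the saddle. By (5.4),
$$\big|\xi^\pm_{j+1}-(1\pm\sqrt{2\pi}\,\varsigma)\xi_j^\pm\big|\le\varsigma\max(|\xi_j^+|,|\xi_j^-|).$$
If $|\xi_0^+|\ge|\xi_0^-|$, this inequality persists forward in time, and $|\xi^+|$ grows by a factor at least $1+\varsigma$ per step. Otherwise the same holds for $\xi^-$ backward in time. Hence $|\xi_0^\pm|\le Ce^{-T/5}$. Since $|dx/dy|\le q^{\sigma-1}$, the lemma follows. ∎

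### 5.3. Breaking a concentrated circle

**Lemma 6.** *Let $q$ be large, and let $\varphi$ be smooth with $\|\varphi'\|_\infty\le1$. Suppose that $F_\varphi$ has an invariant circle with rotation number $\alpha$ whose invariant probability gives mass at least $1/(2q)$ to a closed interval $J$ with $|J|\le e^{-T/5}$. Then there is a smooth periodic $B$, with $\|B'\|_{C^{k_0}}\le C/q$, such that $F_{\varphi+B'}$ has no invariant circle with rotation number $\alpha$.*

*Proof.* Let $g$ be the circle map, and let $\pi$ be its monotone semiconjugacy to the rotation. Put $\delta=1/(12q)$. There is $x_*\in J$ such that $|\pi(x)-\pi(x_*)|\le2\delta$ implies $x\in J$.

Let $0=i_0<i_1<\cdots$ be the times at which $|i_j\alpha-l_j|\le\delta$ for some integer $l_j$. Their gaps are at most $n_0=\lceil Cq^\tau\rceil$. Define
$$\hat x_i=g^{\,i-i_j}(x_*)+l_j\qquad(i_j\le i<i_{j+1}).$$
Then $\hat x_i-i\alpha$ is bounded. Also $|\hat x_{i+1}-g(\hat x_i)|\le|J|$, because at each jump both points lie in the same integer translate of $J$. The sequence takes at most $n_0$ values modulo $1$. So there is a smooth periodic $B\ge0$ that vanishes at every $\hat x_i$ and satisfies
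$$\max B=b:=n_0^{-k_0-2},\qquad\|B\|_{C^{k_0+1}}\le C/n_0 .$$

Suppose that $F_{\varphi+B'}$ has an invariant circle with rotation number $\alpha$, with circle map $\tilde g$ and invariant probability $\tilde\mu$. Put
$$\mathcal E_g(x,X)=\int_{g(x)}^X\big(g^{-1}(\xi)-x\big)\,d\xi,$$
and define $\mathcal E_{\tilde g}$ in the same way. Both are nonnegative, and $\mathcal E_g\le\frac32|X-g(x)|^2$. The partial derivatives of $\mathcal E_g$ are $g(x)-X$ and $g^{-1}(X)-x$.

Let $\Omega'=\tilde g-g$, so that $|\Omega'|\le2$. Comparing derivatives by Herman's formula, we get, for some constant $c$,
$$\mathcal E_g(x,X)+B(X)=\mathcal E_{\tilde g}(x,X)+\Omega(X)-\Omega(x)+c.\tag{5.5}$$
Averaging (5.5) over the pairs $(\hat x_i,\hat x_{i+1})$ gives $c+\alpha\langle\Omega'\rangle\le\frac32|J|^2$. So the periodic function $\Psi=\Omega\circ\tilde g-\Omega+c$ satisfies
$$\Psi\ge B\circ\tilde g\ge0,\qquad\int\Psi\,d\tilde\mu=c+\alpha\langle\Omega'\rangle\le\tfrac32|J|^2 .$$

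Choose $x_0$ with $\Psi(x_0)\ge b$, and let $n=\lceil8/b\rceil$. Take an interval $J'\ni x_0$ with $\tilde\mu(J')=\frac\gamma2n^{-\tau}$. By (1.1), any $n$ consecutive iterates of $J'$ are disjoint on the circle. Hence there are $-n\le i_-<0<i_+\le n$ with $|\tilde g^{\,i_\pm}J'|\le1/n$. By averaging over $J'$, some $x_1\in J'$ satisfies
$$\sum_{|i|\le n}\Psi(\tilde g^ix_1)\le Cn^{1+\tau}|J|^2 .$$

Birkhoff sums of $\Psi$ telescope. So the sums over $i_-\le i<i_+$ for $x_0$ and for $x_1$ differ by at most $4/n\le b/2$. Therefore $b/2\le Cn^{1+\tau}|J|^2$, that is,
$$b^{\tau+2}\le Ce^{-2T/5}.$$
The left side is at least a fixed negative power of $q$, while $T=(\log q)^2$. This is a contradiction for large $q$. ∎

### 5.4. End of the proof

Start from $h_0=\mathrm{id}$ and a large denominator $Q_0$. Given a $Q_i$-slow $h_i$, let $h_{i+1}$ be given by Lemma 4 with $q=Q_i$. Let $Q_{i+1}$ be the least denominator exceeding $Q_i^{A_0/\sigma}$, where we may assume $A_0\ge1$. Then $Q_{i+1}\le Q_i^{A_1}$ for a constant $A_1\ge2$ depending only on $\alpha$. The map $h_{i+1}$ is $Q_{i+1}$-slow as long as $\|\varphi_{h_{i+1}}'\|_\infty\le1$, which (5.6) below guarantees.

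Fix a profile $\varrho_2$ with $\int\varrho_2^3>2A_1^5$. For small $\delta>0$ let $\varrho_1=1+\delta\cos2\pi y$, so that $\int\varrho_1^3=1+\frac32\delta^2$. Take $Q_0\ge1/\delta$ large enough for both profiles. Use $\varrho_1$ until $M(h_i)\ge1/\delta$, and use $\varrho_2$ afterwards.

In the first phase $M(h_i)\ge(1+\delta^2)^i$, so the $i$-th increment has size at most $C\delta(1+\delta^2)^{-i}$. In the second phase $M(h_i)$ grows by a factor at least $A_1^5$ per step, so the sizes are bounded by a geometric sequence starting at $C\delta$. By (5.1), for every $i$,
$$\|\varphi_{h_i}\|_{B^r_{\infty,\varkappa}}\le C\delta^{1-2/\varkappa}.\tag{5.6}$$

Since $(\log Q_i)^4\le A_1^{4i}(\log Q_0)^4$, we eventually reach an index $i$ with $(\log Q_i)^4/M(h_i)\le\delta$. Add to $\varphi_{h_i}$ the function $\varphi_1$ of Lemma 5, with $q=Q_i$; it has size $C\delta$. If an invariant circle with rotation number $\alpha$ still exists, add the function $B'$ of Lemma 6.

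The resulting smooth $\varphi$ has mean zero and norm at most $C\delta^{1-2/\varkappa}$, and $F_\varphi$ has no invariant circle with rotation number $\alpha$. Since $\varkappa>2$, this norm tends to $0$ with $\delta$. ∎

## References

[A] J. Albrecht, *On the existence of invariant tori in nearly-integrable Hamiltonian systems with finitely differentiable perturbations*, Regul. Chaotic Dyn. 12 (2007).

[CW] C.-Q. Cheng, L. Wang, *Destruction of Lagrangian torus for positive definite Hamiltonian systems*, Geom. Funct. Anal. 23 (2013).

[D] J. R. Dorronsoro, *A characterization of potential spaces*, Proc. Amer. Math. Soc. 95 (1985).

[H1] M. R. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau, Vol. 1*, Astérisque 103–104 (1983).

[H2] M. R. Herman, *Sur les courbes invariantes par les difféomorphismes de l'anneau, Vol. 2*, Astérisque 144 (1986).

[LW] Y. Liu, L. Wang, *Moser's twist theorem revisited*, arXiv:2502.10969.

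[Ma] J. Mather, *Destruction of invariant circles*, Ergodic Theory Dynam. Systems 8 (1988).

[Mo] J. Moser, *On invariant curves of area-preserving mappings of an annulus*, Nachr. Akad. Wiss. Göttingen (1962).

[Pa] J. Paulusch, *Invariant Lagrangian tori of class $C^n$ in nearly integrable Hamiltonian systems with $C^{2n}$ perturbations satisfying a Dini condition*, arXiv:2612.03314; see also arXiv:2611.37156.

[Pö] J. Pöschel, *KAM below $C^n$*, preprint (2021).

[R1] H. Rüssmann, *On optimal estimates for the solutions of linear partial differential equations of first order with constant coefficients on the torus*, Lecture Notes in Phys. 38 (1975).

[R2] H. Rüssmann, *On the existence of invariant curves of twist mappings of an annulus*, Lecture Notes in Math. 1007 (1983).

[S] D. Salamon, *The Kolmogorov–Arnold–Moser theorem*, Math. Phys. Electron. J. 10 (2004).

[SZ] D. Salamon, E. Zehnder, *KAM theory in configuration space*, Comment. Math. Helv. 64 (1989).

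[TL1] Z. Tong, Y. Li, *Towards continuity: Universal frequency-preserving KAM persistence and remaining regularity*, arXiv:2302.14361.

[TL2] Z. Tong, Y. Li, *Sharp regularity of a weighted Sobolev space over $\mathbb T^n$ and its relation to finitely differentiable KAM theory*, arXiv:2604.04665.

[W] L. Wang, *Destruction of invariant circles for Gevrey area-preserving twist maps*, arXiv:1403.0986.
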